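\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathcal{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title{Period doubling renormalization for all critical orders in $(1,3]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the period doubling operator on unimodal maps whose critical point has real order $\alpha$. For every $1<\alpha\le3$ we prove that it has exactly one fixed point, that this point is hyperbolic with one unstable direction, and that it attracts every infinitely renormalizable map. The argument is not perturbative. It rests on explicit a priori bounds for the inverse of the diffeomorphic part and on a cone estimate.
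\end{abstract}

\maketitle

\section{Introduction}

Feigenbaum and Coullet--Tresser explained universality in period doubling cascades by conjecturing that a renormalization operator has a unique fixed point, hyperbolic and with a single unstable direction. Experiments support this for maps with a critical point $|x|^\alpha$ of any order $\alpha>1$. For $\alpha=2$, Lanford \cite{La} found a hyperbolic fixed point with the help of a computer. The global theory for even integer orders is due to Sullivan \cite{Su}, McMullen \cite{Mc} and Lyubich \cite{Ly}. It depends on polynomial-like extensions, which do not exist for other orders.

Fixed points exist for all $\alpha>1$, by work of Epstein \cite{E} and Martens \cite{Ma}, and Eckmann and Epstein \cite{EE} showed that Epstein's have an expanding direction. Hyperbolicity has been obtained by perturbation from special orders. Collet, Eckmann and Lanford \cite{CEL} gave a local theory for $\alpha$ near $1$; see \cite{EW} for large $\alpha$. Cruz and Smania \cite{CS} proved hyperbolicity, uniqueness and universality for each periodic combinatorics when $\alpha$ lies in an unspecified neighborhood of $2\mathbb N$. Gorbovickis and Yampolsky \cite{GY} extended this to bounded combinatorics, again near $2\mathbb N$. Recently Smania \cite{Sm} proved monotonicity of entropy and density of hyperbolicity in the family $|x|^\alpha+c$ for all $\alpha>1$. Those theorems do not concern the renormalization operator, and we do not use them.

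For period doubling we replace the small neighborhood of $2$ in \cite{CS} by the whole interval $(1,3]$. As in that paper, a unimodal map $\phi\circ q_t$, with $q_t(x)=-2t|x|^\alpha+2t-1$, is regarded as a pair $(\phi,t)$.

\begin{thmA}
For every $1<\alpha\le3$, an iterate of the period doubling operator, acting on analytic pairs, has a hyperbolic fixed point whose stable manifold has codimension one.
\end{thmA}

\begin{thmB}
For every $1<\alpha\le3$, this point is the only fixed point, and the only periodic point, of the period doubling operator among $C^3$ pairs.
\end{thmB}

\begin{thmC}
For every $1<\alpha\le3$, the renormalizations of each infinitely renormalizable $C^3$ pair converge to the fixed point. For analytic pairs the convergence is exponential.
\end{thmC}

The same is expected for all $\alpha>1$ and all combinatorics. We do not prove this: both $\alpha>3$ and the other combinatorics are outside our results. The number $3$ comes from our constants and should have no dynamical meaning.

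Working with the inverse of the diffeomorphic part, a map preserving half-planes, is Epstein's idea \cite{E}. Passing to bi-infinite towers of such maps goes back to Sullivan and McMullen. What we add is an explicit convex set that contains every tower, and a norm in which the operator satisfies a cone condition on this entire set. No quasiconformal deformation is needed, even for $\alpha=2$. The numerical inequalities can be checked with a pocket calculator.

The paper is organized in the following way. Section 2 introduces the operator and the inverse coordinates, and Section 3 gives the precise statements. Section 4 contains the a priori bounds, and Section 5 the cone condition. The main results are deduced in Section 6. Some inequalities in the single variable $\alpha$ are left to the appendix.

\section{Preliminaries}

\subsection{Some notations}
Throughout, $1<\alpha\le3$ and
\[
\beta=1-1/\alpha\in(0,2/3].
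\]
Let $D_\delta$ be the complex $\delta$-neighborhood of $[-1,1]$. Let $\A_\delta$ be the affine Banach space of holomorphic maps on $D_\delta$ that are continuous on its closure and fix $\pm1$.

For an open interval $I$, let $\E(I)$ be the class of univalent maps on $\mathbb C\setminus(\mathbb R\setminus I)$ that are real on $I$. These classes are closed under composition, and under taking the $\alpha$-th root of a map that is positive on $I$. Their members have nonnegative Schwarzian derivative on $I$. Those with a given value and derivative at a given point form a compact family.

\subsection{Renormalization of a pair}
A \emph{pair} $(\phi,t)$ consists of an increasing diffeomorphism $\phi$ of $[-1,1]$ and a number $t\in[0,1]$. We write $f$ both for the pair and for the map $\phi\circ q_t$. We call $f$ \emph{renormalizable} if it has a fixed point $p\in(0,1)$ and $f^2(0)\ge-p$. Then
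\[
\R f(x)=-f^2(px)/p .
\]
This is again a pair. Its diffeomorphic part is the affine rescaling of the branch of $\phi\circ q_t\circ\phi$ that contains $q_t(0)$ in its domain and has image $[-p,p]$. This is the period doubling case of the operator in \cite[\S2.3]{CS}.

\subsection{Inverse coordinates}
Let $f$ be three times renormalizable. Put $g(x)=f(f(0)x)/f(0)$, so that $g(0)=1$ and $g(1)=-\lambda$ with $0<\lambda<1$. Inverting $\phi$ gives a decreasing diffeomorphism $H$, defined at least on $[-1,1]$, with
\[
H(1)=0,\qquad H'(1)=-1,\qquad H(g(x))=H(-\lambda)|x|^\alpha .
\]
We call $(H,\lambda)$ the \emph{inverse coordinates} of $f$. They determine $\R f$. Objects attached to $\R f$ carry a hat. Put
\[
\xi=-\lambda x,\qquad \Psi(x)=\bigl(H(\xi)/H(-\lambda)\bigr)^{1/\alpha},\qquad z=\Psi(-\hat\lambda).
\]
Thus $\Psi(x)$ is the positive preimage of $\xi$ under $g$. From $\hat g(x)=-g^2(\lambda x)/\lambda$ we get $z=g(\lambda)\ge\lambda$ and
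\begin{gather}
\hat H=H\circ\Psi/\Psi'(1),\label{H}\\
F(H,\lambda,\hat\lambda):=\alpha\log\lambda+\log H(-\lambda)-\log H(z)=0.\label{F}
\end{gather}

Let $S$ be the Schwarzian derivative of $H$, and define
\[
\nu=-\frac{H''}{H'},\qquad b=\nu(0),\qquad \eta=-\frac{H'}{H},\qquad u=\frac{H}{|H'|^{1/2}},\qquad k=-\frac{u'}u=\eta-\frac\nu2 .
\]
Both $u$ and $|H'|^{-1/2}$ solve $y''+Sy/2=0$, and
\begin{equation}\label{ode}
\nu'=-S-\nu^2/2,\qquad k'=k^2+S/2,\qquad \eta'=k^2-\nu^2/4 .
\end{equation}
In particular $(b,S)$ determines $H$. Write $r=\lambda/\alpha$. Then $\Psi'=r\eta(\xi)\Psi$, and \eqref{H} gives
\begin{align}
\hat\nu(x)&=\lambda\beta k(\xi)-\lambda(1-\beta/2)\nu(\xi)+\Psi'\,\nu(\Psi),\label{nu}\\
\hat S(x)&=\lambda^2S(\xi)+\lambda^2\Gamma\,\eta(\xi)^2,\qquad
\Gamma=\beta(1-\beta/2)+\alpha^{-2}\Psi^2S(\Psi).\label{S}
\end{align}

\begin{lemma}\label{comp}
Let $x<1$ and suppose $S\ge0$ on $[x,1]$. Then $\nu$ is nonincreasing there, $u(x)\le1-x$ and $k(x)\le1/(1-x)$. Moreover:
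\begin{enumerate}
\item[(a)] If $\nu(1)\ge-m$ with $m\ge0$, then $\eta(x)\ge\frac1{1-x}-\frac m2$.
\item[(b)] If $S\le2\kappa^2$ on $[x,1]$ and $\kappa(1-x)<\pi$, then $k(x)\ge\kappa\cot\kappa(1-x)$ and $u(x)\ge\kappa^{-1}\sin\kappa(1-x)$.
\item[(c)] If $H$ is a diffeomorphism with $S\ge0$ on $(-B,B')\supset[x,1]$, then $\nu(x)\le\frac2{x+B}$ and $\eta(x)\ge\frac1{1-x}-\frac1{B'-x}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertions follow from \eqref{ode} and the concavity of $u$, and (b) is Sturm's comparison theorem. We have $1/\eta(x)=\int_x^1H'(y)/H'(x)\,dy$. In (a) the integrand is at most $e^{m(y-x)}$. In (c) the function $|H'|^{-1/2}$ is positive and concave on $(-B,B')$. This bounds its logarithmic derivative $\nu/2$, and shows that the integrand is at most $(B'-x)^2/(B'-y)^2$.
\end{proof}

\section{Precise statements of the main results}

We take the analytic setting from \cite[Theorem 3.1 and Definition 3.3]{CS}, where it is constructed for every $\alpha>1$.

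\begin{theorem}[Complex bounds, \cite{CS}]\label{cb}
There is $\delta_0>0$ such that, for every infinitely renormalizable analytic pair $f$, the diffeomorphic part of $\R^nf$ is univalent on $D_{\delta_0}$ for all large $n$. For $0<\delta<\delta_0/4$ there is $N$ such that, near any analytic fixed point of $\R$, the iterate $\R^N$ extends to a compact holomorphic operator $\widetilde\R$ on $\A_\delta\times\mathbb C$.
\end{theorem}

Fix such $\delta$ and $N$. The next two results contain Theorems A, B and C.

\begin{theorem}[Uniqueness and universality]\label{univ}
Let $1<\alpha\le3$. There is an analytic pair $f^*=(\phi^*,t^*)$, fixed by $\R$, such that $\R^nf\to f^*$ in $C^0([-1,1])\times[0,1]$ for every infinitely renormalizable $C^3$ pair $f$. If $f$ is analytic, the convergence is exponentially fast in $\A_\delta\times\mathbb C$.
\end{theorem}

\begin{theorem}[Hyperbolicity]\label{hyp}
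Let $1<\alpha\le3$. The operator $D\widetilde\R(f^*)$ has one algebraically simple eigenvalue of modulus greater than $1$. The rest of its spectrum lies in the open unit disc.
\end{theorem}

\section{A priori bounds}

\subsection{Towers}

\begin{definition}
A \emph{tower} is a sequence $(H_n,\lambda_n)_{n\in\mathbb Z}$ with $\lambda_n>0$ and $L:=\sup\lambda_n<1$, such that $H_n\in\E((-1/L,1/L^2))$, $H_n(1)=0$, $H_n'(1)=-1$, and consecutive terms satisfy \eqref{H}, \eqref{F} and $z\ge\lambda$.
\end{definition}

We need the real bounds \cite[Theorem VI.2.1]{MS} in the following form; see also \cite[Lemma 4.1 and Proposition 4.4]{CS}. Let $f$ be an infinitely renormalizable $C^3$ pair, and let $I^n_0\ni0,I^n_1,\dots,I^n_{2^n-1}$ be its cycle of restrictive intervals of level $n$. Then
\begin{equation}\label{rb}
\inf_n\frac{|I_0^{n+1}|}{|I_0^n|}>0,\qquad \sum_i|I_i^n|\to0,\qquad
\sup_n\sum_{i\ne0}\frac{|I_i^n|}{\operatorname{dist}(I_i^n,0)}<\infty .
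\end{equation}

\begin{lemma}\label{limit}
Let $f$ be as above. Every sequence $n_j\to\infty$ has a subsequence along which $\R^{n_j+n}f$ converges uniformly, for each $n\in\mathbb Z$, to an analytic pair. The limits form an orbit of $\R$, and their inverse coordinates form a tower.
\end{lemma}

\begin{proof}
This is standard. The diffeomorphic part $\phi_n$ of $f_n=\R^nf$ is a composition of rescaled pieces of $\phi$ and of $q_t$. By \eqref{rb}, the total distortion of the former tends to $0$ and that of the latter is bounded. Hence $\|\phi_n-\psi_n\|_{C^0}\to0$, where $\psi_n$ is the composition of the pieces of $q_t$ alone. The factors of $\psi_n^{-1}$ are rescaled roots. They are defined on a fixed neighborhood of $[-1,1]$ and have summable distortion there. So $\psi_n^{-1}\in\E((-1-\epsilon,1+\epsilon))$ for a fixed $\epsilon>0$, and a diagonal argument gives the limits.

The maps $f_n$ are uniformly Lipschitz, and their positive fixed points $p_n<f_n(0)$ stay away from $0$. Since $f_n^2(0)=-p_nf_{n+1}(0)<0$, the difference $f_n(0)-p_n$ also stays away from $0$. So the ratios $p_nf_{n+1}(0)/f_n(0)$ stay in a compact subset of $(0,1)$. It only remains to extend the maps $H_n$ of the limit orbit, which belong to $\E((-1-\epsilon,1+\epsilon))$.

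Put $T_n=(-1/\lambda_{n-1},1/(\lambda_{n-1}\lambda_{n-2}))$. By \eqref{H}, each $H_n$ extends over $(-1/\lambda_{n-1},1]$. Hence $\Psi_n\in\E(T_{n+1})$. For $x\in T_{n+1}$ and $\xi=-\lambda_nx$,
\[
\Psi_n(x)^\alpha=\frac{H_{n-1}(\Psi_{n-1}(\xi))}{\lambda_{n-1}^\alpha H_{n-1}(-\lambda_{n-1})}<\lambda_{n-1}^{-\alpha},
\]
so $\Psi_n(T_{n+1})\subset T_n$. Also $\Psi_n'(1)=\lambda_n^\alpha H_n(-\lambda_n)/H_{n+1}(-\lambda_{n+1})$. Thus $\Psi_{n-j}\circ\dots\circ\Psi_{n-1}\in\E(T_n)$ fixes $1$, and its derivative there tends to $0$ as $j\to\infty$. By Koebe's theorem these maps tend to $1$ locally uniformly. Iterating \eqref{H} now gives $H_n\in\E(T_n)$.
\end{proof}

\subsection{Explicit bounds}
For $a\ge2$ put
\[
\Lambda_a=\frac{\alpha}{\alpha+a},\qquad \omega_a=\Lambda_a\Bigl(1-\frac\beta2\Bigr)=\frac{\alpha+1}{2(\alpha+a)} .
\]
Both increase with $\alpha$. We reserve the plain letters for $a=2.6$:
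\[
\Lambda=\Lambda_{2.6}\le\tfrac{15}{28}<0.536,\quad \Lambda^2<0.287,\quad \omega=\omega_{2.6}\le\tfrac5{14},\quad J=[-\Lambda,1].
\]

\begin{definition}
Let $\K$ be the set of $C^4$ diffeomorphisms $H$ on $J$ with $H(1)=0$, $H'(1)=-1$ and
\begin{gather*}
\nu\ge0,\qquad S\ge0,\qquad |S'|\le0.9\beta\qquad\text{on }J,\\
S\le0.5\beta\ \text{ on }[0,1],\qquad S(-s)\le0.68\beta,\quad \nu(-s)\le\beta(0.6+0.41s)\ \text{ for }0\le s\le\Lambda .
\end{gather*}
\end{definition}

The set $\K$ is convex in the coordinates $(b,S)$. Indeed, a convex combination $\bar\nu$ of solutions of $\nu'=-S-\nu^2/2$ is a subsolution for the combined $S$. So the true solution with the same value at $0$ is at least $\bar\nu$ on $[0,1]$ and at most $\bar\nu$ on $[-\Lambda,0]$. It is also nonincreasing.

Let $H\in\K$ and $0<\lambda\le\Lambda$. Lemma \ref{comp}, \eqref{ode} and Lemma \ref{A1} give the following estimates, none of which uses the bound on $S'$:
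\begin{equation}\label{list}
\begin{gathered}
\tfrac1{1-x}\le\eta\le\tfrac1{1-x}+\tfrac\nu2,\qquad 0.53\le k\le\tfrac1{1-x},\qquad 0\le\eta'\le k^2;\\
\eta(-s)\le\min\{1+0.3\beta,\ 1.2-0.51s\},\qquad r\eta(-s)\le0.28\qquad(0\le s\le\Lambda);\\
\eta\le1.603,\qquad \eta'\le1.968,\qquad r\eta\le0.31\qquad\text{on }[-\Lambda,\Lambda^2];\\
r\beta\le0.12,\qquad \lambda^2\Gamma\le0.2073\beta,\qquad \lambda\Gamma\le\tfrac5{12}\beta .
\end{gathered}
\end{equation}
The constants $0.53$ and $0.2073$ are computed in Step 4 below.

\begin{proposition}\label{apriori}
In every tower, $\lambda_n\le\Lambda$ and $H_n\in\K$ for all $n$.
\end{proposition}

\begin{proof}
By compactness, all derivatives of the $H_n$ are bounded on $[-1,1]$ uniformly in $n$. Put
\[
m=\sup_n\max\{0,-\nu_n(1)\},\qquad \bar b=\sup_n\max\{0,b_n\}.
\]
We improve the bounds for $L$ and $m$ in turn.

\smallskip
\emph{Step 1: $L<\Lambda_2$.}
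By \eqref{F},
\begin{equation}\label{key}
(z/\lambda)^\alpha=H(\lambda\hat\lambda)/H(z)\ge\exp\int_{L^2}^z\eta .
\end{equation}
Take levels along which $\lambda\to L$ and $z\to x\in[L,1]$. Lemma \ref{comp}(c), with $B'=L^{-2}$, gives
\[
(x/L)^\alpha(1-x)(1+L^2)\ge1-L^2x .
\]
Write $x=L+(1-L)v/2$ with $0\le v\le2$. If $L\ge\Lambda_2$, then $L>1/3$ and $(x/L)^\alpha\le(1+v/\alpha)^\alpha\le(1+v/3)^3$. Therefore
\[
\Bigl(1+\frac v3\Bigr)^3\Bigl(1-\frac v2\Bigr)\ge1+\frac{L-L^2v/2}{1+L^2}\ge\frac54-\frac14\max\{0,v-1\}.
\]
The left side is concave, with maximum $625/512<5/4$. At $v=1$ it has value $32/27$ and slope $-8/27$. This is a contradiction.

Hence $\lambda\le3/5$ and $r\le1/3$. Lemma \ref{comp}(c) now gives $\bar b\le2\Lambda_2$. It also gives, for $\tau=\Psi'(1)=r\eta(-\lambda)$,
\begin{equation}\label{tau}
0.328\,r\le\tau\le\frac{\Lambda_2}{\alpha(1-\Lambda_2^2)}\le\frac38 .
\end{equation}

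\smallskip
\emph{Step 2: $m\le0.57\beta$.}
Suppose $L\le\Lambda_a$, and let $-\Lambda_a\le x\le0$. Since $z\ge\lambda$, \eqref{F} gives $\Psi(-1)\ge\lambda$. So $\Psi(x)\ge\xi$ and $\nu(\Psi)\le\nu(\xi)$. By \eqref{nu},
\[
\hat\nu(x)\le\frac{\lambda\beta}{1-\xi}+r\Bigl(\eta(\xi)\Psi-\frac{\alpha+1}2\Bigr)\nu(\xi).
\]
If $\nu(\xi)\le0$, the last term is at most $\omega_am$. Otherwise we use $\nu(\xi)\le\bar b$, $\Psi\le1$ and $\eta(\xi)\le(1-\Lambda_2^2)^{-1}+\bar b/2$. At every level we obtain
\begin{equation}\label{up}
\nu(x)\le\frac{\Lambda_a\beta}{1+\Lambda_ax}+\max\{\omega_am,Q\},\qquad
Q=\frac{\bar b}3\Bigl(\frac18-\frac{\alpha-1}4+\frac{\bar b}2\Bigr).
\end{equation}
As $\bar b/2\le\Lambda_2\le\frac13+\frac29(\alpha-1)$, we have $Q\le0.153\bar b$. Take $a=2$ and $x=0$. If $Q>0.4m$, then $\bar b\le0.71\beta$ and $Q\le0.11\beta$.

Suppose $m=\mu\beta$ with $\mu\ge0.57$. Then $Q\le0.4m$, so $\nu(-\lambda)\le\beta(\frac{15}{16}+0.4\mu)$. At $x=1$, formula \eqref{nu} reads $\hat\nu(1)=\alpha\beta\tau-\lambda\nu(-\lambda)+\tau\nu(1)$. Hence
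\[
-\hat\nu(1)/\beta-\mu\le\lambda\bigl(\tfrac{15}{16}+0.4\mu\bigr)-\tau(\alpha-\mu)-\mu .
\]
By \eqref{tau} the right side decreases with $\mu$. At $\mu=0.57$ it is at most $0.8375\lambda+0.187r-0.57<-0.005$. This contradicts the definition of $m$.

So $m\le0.57\beta$ and $\bar b\le0.83\beta$. Since $\theta\beta-(\alpha-1)/4\le(\sqrt\theta-1/2)^2$ for $\theta>0$, we get
\begin{equation}\label{Q}
Q\le0.041\beta,\qquad\text{and}\qquad Q\le0.026\beta\ \text{ if }\bar b\le0.6\beta .
\end{equation}

\smallskip
\emph{Step 3: a bound for $m$ gives a bound for $L$.}
Let $(a,\mu)$ be $(2.4,\,0.57)$ or $(2.6,\,0.18)$, and suppose $m\le\mu\beta$. We claim that $L<\Lambda_a$. Using Lemma \ref{comp}(a) in \eqref{key}, we find
\[
L^\alpha(1-L^2)e^{mL^2/2}\le\max_{0\le x\le1}x^\alpha(1-x)e^{mx/2}.
\]
As $m\le0.4$, the maximum is attained at some $x\le(\alpha+0.2)/(\alpha+1.2)$. The left side increases with $L$ on $[0,\Lambda_2]$. So if $L\ge\Lambda_a$, Lemma \ref{A2} gives
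\[
\Phi_a(\alpha):=\log\frac{\Lambda_a^\alpha(1-\Lambda_a^2)(\alpha+1)^{\alpha+1}}{\alpha^\alpha}
\le\frac m2\Bigl(\frac{\alpha+0.2}{\alpha+1.2}-\Lambda_a^2\Bigr)\le\frac{\mu\beta}4 .
\]
The last quantity is at most $\mu/8$ for $\alpha\le2$, and at most $\mu/6$ for $\alpha\le3$. This contradicts the lower bounds for $\Phi_a$ in Lemma \ref{A2}.

\smallskip
\emph{Step 4: bounds for $S$ and $k$.}
Keep the assumptions of Step 3. We derive the entries of the following table from left to right.
\[
\begin{array}{cc|ccccccccc}
a&\mu&\Lambda_a\le&\omega_a\le&\varepsilon&\eta_0&\eta_1&s_+&s_-&G&k_0\\ \hline
2.4&0.57&5/9&10/27&0.212&1.26&1.71&0.64&0.87&0.228&0.48\\
2.6&0.18&15/28&5/14&9/140&1.2&1.603&0.5&0.68&0.2073&0.53
\end{array}
\]
By \eqref{up} and \eqref{Q},
\begin{equation}\label{up2}
\nu(x)\le\beta\Bigl(\frac{\Lambda_a}{1+\Lambda_ax}+\varepsilon\Bigr)\qquad(-\Lambda_a\le x\le0).
\end{equation}
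Now use $\eta\le1/(1-x)+\nu/2$. On $[-\Lambda_a,0]$ the resulting bound is convex and largest at $0$, so $\eta\le\eta_0$ there. On $[0,\Lambda_a^2]$ we get $\eta\le\eta_1$.

Let $\theta\ge1$ be the least number such that, at all levels, $S\le\theta\beta s_+$ on $[0,1]$ and $S\le\theta\beta s_-$ on $[-\Lambda_a,0]$. Then
\[
\lambda^2\Gamma\le\theta\beta\,\frac{\alpha(\alpha+1)/2+s_+}{(\alpha+a)^2}\le\theta\beta G,
\]
because the fraction increases with $\alpha$. In both rows,
\[
\Lambda_a^2s_-+G\eta_0^2<s_+,\qquad \Lambda_a^2s_++G\eta_1^2<s_- .
\]
So \eqref{S} forces $\theta=1$. Lemma \ref{comp}(b), with $\kappa^2=s_-/3$, then gives $k\ge k_0$ on $[-\Lambda_a,1)$.

\smallskip
\emph{Step 5: $m=0$.}
By Step 2 the first row of the table applies. Formula \eqref{nu} at $x=1$, together with \eqref{tau} and \eqref{up2}, gives
\[
\tfrac58m\le\beta\Bigl[\tfrac59\Bigl(\tfrac{10/27}{1-25/81}-0.48\Bigr)+\tfrac{10}{27}\cdot0.212\Bigr]\le0.11\beta .
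\]
Hence $m\le0.18\beta$, and the second row applies. It gives $L<\Lambda$ and the upper bounds for $S$ and $\nu$ in the definition of $\K$. In particular $\bar b\le0.6\beta$. We repeat the last computation with \eqref{up}, \eqref{Q} and $\omega/(1-\Lambda^2)\le0.501$:
\[
\tfrac58m\le\Lambda\max\bigl\{0,\ 0.501\beta+\max\{\omega m,0.026\beta\}-0.53\beta\bigr\}\le\Lambda\omega m\le\tfrac15m .
\]
So $m=0$, that is, $\nu\ge0$ on $J$.

\smallskip
\emph{Step 6: the bound for $S'$.}
Differentiating \eqref{S},
\[
\hat S'=-\lambda^3\bigl(S'+2\Gamma\eta\eta'\bigr)(\xi)+(r\eta(\xi))^3\,W,\qquad
W:=2\Psi^2S(\Psi)+\Psi^3S'(\Psi).
\]
Let $\theta\beta$ be the supremum of $|S'|$ over $J$ and all levels. By \eqref{list}, $\theta\le0.154\,\theta+0.702+0.03(1+\theta)$. So $\theta\le0.9$.
\end{proof}

\section{The derivative of the renormalization operator}

In this section $H\in\K$ and $\lambda,\hat\lambda\in(0,\Lambda]$ are independent variables. We define $\hat b$ and $\hat S$ by \eqref{nu} and \eqref{S}, and we do not assume $F=0$. For a variation $h=(\dot b,\dot S)$ of $H$, put
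\[
\|h\|=\max\Bigl\{\tfrac32|\dot b|,\ \sup_{[0,1]}|\dot S|,\ \tfrac1{1.3}\sup_{[-\Lambda,0]}|\dot S|\Bigr\}.
\]
Until Proposition \ref{cone}, a dot denotes the derivative in a direction $h$ with $\|h\|\le1$, with $\lambda$ and $\hat\lambda$ fixed.

\subsection{Variation of $\eta$}
Linearizing \eqref{ode} gives
\[
\dot\nu(x)=\frac{H'(x)}{H'(0)}\dot b-\int_0^x\frac{H'(x)}{H'(y)}\dot S(y)\,dy,\qquad
\dot k(x)=-\frac12\int_x^1\frac{u(y)^2}{u(x)^2}\dot S(y)\,dy .
\]
Therefore
\begin{equation}\label{ker}
\begin{gathered}
\dot\eta(x)=\frac{H'(x)}{2H'(0)}\dot b-\int_JK(x,y)\dot S(y)\,dy,\\
K(x,y)=\frac{H'(x)}{2H'(y)}\Bigl(\min\Bigl\{1,\frac{H(y)}{H(x)}\Bigr\}^2-\mathbf 1_{y<0}\Bigr).
\end{gathered}
\end{equation}
On $[0,1]$, Lemma \ref{comp}(b) gives $u(x)^2\ge\frac{17}{18}(1-x)^2$, so $|\dot k(x)|\le0.18(1-x)$. Recall that $|H'|$ is nonincreasing and $k\ge0.53$. For $x<y<0$,
\[
2|K(x,y)|=e^{\int_x^y\nu}-e^{-2\int_x^yk}\le e^{0.55(y-x)}-e^{-2(y-x)}\le2.55(y-x).
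\]
It follows that, for $0\le x<1$ and $0\le s\le\Lambda$,
\begin{equation}\label{kb}
\begin{gathered}
\int_0^1K(x,y)\,dy\le0.18+0.32x,\qquad \int_0^1K(-s,y)\,dy\le0.18e^{-1.06s},\\
1.3\int_{-\Lambda}^0|K(-s,y)|\,dy\le0.83s^2,\qquad \frac{H'(-s)}{H'(0)}\le e^{0.474s}.
\end{gathered}
\end{equation}
The resulting bound for $|\dot\eta(-s)|$ is convex in $s$. Replacing it by a chord, we get
\[
|\dot\eta(x)|\le0.514+0.32x,\qquad |\dot\eta(-s)|\le0.514+0.48s .
\]
We also have
\[
\frac{\dot\Psi}\Psi=-\frac1\alpha\int_{-\lambda}^\xi\dot\eta,\qquad
\frac{\partial_\lambda\Psi}\Psi=\frac{x\eta(\xi)-\eta(-\lambda)}\alpha .
\]
With \eqref{list} this yields the following upper bounds.
\begin{equation}\label{tab}
\begin{array}{c|ccc}
&|\eta\dot\eta|(\xi)&\beta|\dot\Psi/\Psi|&|\partial_\lambda\Psi/\Psi|\\ \hline
0\le x\le1&0.715&0.078&1\\
-\Lambda\le x\le0&0.972&0.114&1.31
\end{array}
\end{equation}

\subsection{The contracted directions}

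\begin{lemma}\label{forward}
We have
\[
\begin{array}{lll}
|\dot{\hat S}|\le0.661,&|\partial_\lambda\hat S|\le2.08\beta&\text{on }[0,1],\\[2pt]
|\dot{\hat S}|\le0.673,&|\partial_\lambda\hat S|\le3.82\beta&\text{on }[-\Lambda,0],\\[2pt]
|\dot{\hat b}|\le0.476,&|\partial_\lambda\hat b|\le1.18\beta .
\end{array}
\]
\end{lemma}

\begin{proof}
The quantity $W$ of Step 6 satisfies $|W|\le1.9\beta$. In the next two formulas, functions without an argument are evaluated at $\xi$, except for $\Psi$, $\Gamma$ and $W$, which are evaluated at $x$. By \eqref{S},
\begin{align*}
\dot{\hat S}&=\lambda^2\dot S+2\lambda^2\Gamma\eta\dot\eta+(r\eta)^2\bigl(\Psi^2\dot S(\Psi)+W\dot\Psi/\Psi\bigr),\\
\partial_\lambda\hat S&=\lambda(2S+\xi S')+2\lambda\Gamma(\eta^2+\xi\eta\eta')+(r\eta)^2\,W\partial_\lambda\Psi/\Psi .
\end{align*}
We insert \eqref{list} and \eqref{tab}, noting that $2\lambda^2\Gamma\le0.2764$. For $x\ge0$ write $\xi=-s$. Then $0\le s\eta'\le\eta$, and
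\begin{align*}
|\dot{\hat S}|&\le0.287\cdot1.3+0.2764\cdot0.715+0.28^2(1+1.9\cdot0.078)\le0.661,\\
|\partial_\lambda\hat S|/\beta&\le0.536(1.36+0.9s)+\tfrac56(1.2-0.51s)^2+0.28^2\cdot1.9\le2.08 .
\end{align*}
The second bound is largest at $s=0$. For $x\le0$,
\begin{align*}
|\dot{\hat S}|&\le0.287+0.2764\cdot0.972+0.31^2(1+1.9\cdot0.114)\le0.673,\\
|\partial_\lambda\hat S|/\beta&\le0.536(1+0.287\cdot0.9)+\tfrac56\cdot1.603\,(1.603+0.287\cdot1.968)\\
&\qquad+0.31^2\cdot1.9\cdot1.31\le3.82 .
\end{align*}

Now let $x_0=\Psi(0)$, $\psi=\Psi'(0)$ and $V=\nu(x_0)+x_0\nu'(x_0)$. On $[0,1]$ we have $0\le\nu\le0.6\beta$ and $0\le-\nu'\le0.62\beta$, so $|V|\le0.62\beta$. Also
\[
\psi\le r(1+0.3\beta)\le\min\{0.28,\ \lambda(1-\beta/2)\}.
\]
By \eqref{nu},
\[
\dot{\hat b}=\bigl[\psi\dot\nu(x_0)-\lambda(1-\beta/2)\dot b\bigr]+\lambda\beta\dot k(0)+rx_0\nu(x_0)\dot\eta(0)+\psi V\dot x_0/x_0 .
\]
The coefficient of $\dot b$ in $\dot\nu(x_0)$ lies in $[e^{-0.4},1]\subset[0.67,1]$, and the rest of $\dot\nu(x_0)$ has modulus at most $1$. So, by Lemma \ref{A1}, the bracket has modulus at most
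\[
\tfrac23\bigl(\lambda(1-\beta/2)-0.67\psi\bigr)+\psi\le\tfrac23\omega+0.554\psi\le0.36 .
\]
The other three terms are at most $0.0643$, $0.0371$ and $0.0136$ in modulus. Finally,
\[
\partial_\lambda\hat b=\bigl[\beta k(0)-(1-\beta/2)b+\psi\nu(x_0)/\lambda\bigr]+\psi V\partial_\lambda x_0/x_0 .
\]
This bracket lies in $[-0.07\beta,\beta]$, and the last term has modulus at most $0.174\beta$.
\end{proof}

\subsection{The expanded direction}

\begin{lemma}\label{backward}
Let $B=-\partial_{\hat\lambda}F$. Then
\[
0<B\le2.1,\qquad \partial_\lambda F\ge B+3.75\beta,\qquad |\dot F|\le0.546 .
\]
\end{lemma}

\begin{proof}
Put $w=\lambda\hat\lambda$, $\eta_-=\eta(-\lambda)$, $\eta_+=\eta(w)$ and
\[
c=\int_{-\lambda}^w\eta,\qquad E=\frac{z\eta(z)}\alpha,\qquad\text{so that } z=e^{-c/\alpha}.
\]
Differentiating \eqref{F}, we find
\begin{equation}\label{dF}
\begin{gathered}
B=E\lambda\eta_+,\qquad \partial_\lambda F=\frac\alpha\lambda+\eta_--E(\eta_-+\hat\lambda\eta_+),\\
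\dot F=\int_w^z\dot\eta-(E-1)\int_{-\lambda}^w\dot\eta .
\end{gathered}
\end{equation}
By \eqref{list},
\begin{equation}\label{c}
0.8\lambda\le\log\frac{1+\lambda}{1-w}\le c\le\log\Bigl(1+\frac\alpha{2.6}\Bigr)+0.516\beta\Lambda .
\end{equation}
Hence $c\le0.952$, $c/\alpha\le0.388$ and $z\ge0.67>w$. Moreover
\begin{equation}\label{E}
0\le E-\frac1{\alpha(e^{c/\alpha}-1)}\le\frac{0.3\beta}\alpha .
\end{equation}
Since $\frac1v-\frac12\le\frac1{e^v-1}\le\frac1v-\frac12+\frac v{12}$ for $v>0$, this gives $0.846\le E\le1/c$. In particular $B\le1.603/0.8\le2.1$.

\smallskip
\emph{The derivative in $\lambda$.}
The function $v/(e^v-1)$ has slope at least $-1/2$. So \eqref{E} gives
\[
E\le\frac1{e^c-1}+\epsilon,\qquad \epsilon=\beta\Bigl(\frac12+\frac{0.3}\alpha\Bigr)\le\min\{0.4,\,0.8\beta\}.
\]
Let $l=\lambda+w$ and $v=0.82\beta l\le0.45$. Integrating $H'$ over $[-\lambda,w]$, where $0\le\nu\le0.82\beta$, we get
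\[
e^c-1\ge\eta_+l,\qquad 1-e^{-c}\ge\eta_-l\,\frac{1-e^{-v}}v\ge\frac{\eta_-l}{1+0.45\beta l}.
\]
Together with $e^{-c}\le(1-w)/(1+\lambda)$, these imply
\[
\frac{\eta_-+(\lambda+\hat\lambda)\eta_+}{e^c-1}\le\frac1\lambda-\frac{1-0.45\beta}{1+\lambda}+\frac1{1+\hat\lambda}.
\]
As $\epsilon\eta_+\le0.642<1/(1+\Lambda)$, we have $1/(1+\hat\lambda)+\epsilon\hat\lambda\eta_+\le1$. Also $\eta_-\ge1/(1+\lambda)$ and $\epsilon\lambda\eta_+\le0.31\beta(\alpha/2+0.3)$. Therefore
\[
\partial_\lambda F-B\ge\frac{\alpha\beta}\lambda+\frac{2-1.25\beta}{1+\lambda}-1-\beta(0.155\alpha+0.093).
\]
The right side is smallest at $\lambda=\Lambda$. There $1.25/(1+\Lambda)\le0.979$ and $2/(1+\Lambda)-1=1.3/(\alpha+1.3)\ge0.565/\alpha$. Hence
\[
\frac{\partial_\lambda F-B}\beta\ge2.373+0.845(\alpha-1)+\frac{0.565}{\alpha-1}\ge3.75 .
\]

\smallskip
\emph{The derivative in $H$.}
We insert \eqref{ker} in \eqref{dF} and use the cancellation between the two integrals. Put $y_1=H(z)/H(-\lambda)$, $y_2=H(w)/H(-\lambda)=z^\alpha$ and
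\[
\Theta=(y_2-y_1)-(E-1)(1-y_2)=1-y_1-E(1-y_2).
\]
Since $H$ is convex, $y_1\le1-z$ and $y_1/y_2\le(1-z)/(1-w)\le1/2$. From \eqref{E} and $E\le1/c$,
\[
z^2\le z^{(\alpha+1)/2}\le\frac{z(1-z^\alpha)}{\alpha(1-z)}\le E(1-y_2)\le1 .
\]
Thus $\Theta\ge-y_1$ and $|\Theta|\le1-z^2$. The contribution of $\dot b$ to $\dot F$ is $\Theta\dot b\,H(-\lambda)/(2|H'(0)|)$. By \eqref{kb}, $H(-\lambda)\le1.611|H'(0)|$. So this contribution has modulus at most $0.537(1-z^2)$.

We claim that the contribution of $\dot S$ has modulus at most $0.18z+0.16z^2+0.057$.

Suppose first that $E\ge1$, and fix $y>0$. The density of $K(x,y)\,dx$ with respect to $|H'(x)|\,dx$ is positive and nondecreasing in $x$. Also $(E-1)(1-y_2)\le y_2\le2(y_2-y_1)$. Hence
\[
0\le(E-1)\int_{-\lambda}^wK(x,y)\,dx\le2\int_w^zK(x,y)\,dx .
\]
So the restriction of $\dot S$ to $[0,1]$ contributes at most
\[
\int_w^z\int_0^1K(x,y)\,dy\,dx\le0.18z+0.16z^2 .
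\]
By \eqref{kb} and \eqref{c}, its restriction to $[-\Lambda,0]$ contributes at most $(1.25/\lambda-1)\cdot0.83\lambda^3/3\le0.057$.

If $E<1$, the first integral in \eqref{dF} again gives at most $0.18z+0.16z^2$. By \eqref{kb}, the part of $\dot\eta$ due to $\dot S$ has modulus at most $0.341$ on $[-\lambda,w]$. So the second integral gives at most $0.154\cdot0.823\cdot0.341<0.057$. This proves the claim.

In total $|\dot F|\le0.594+0.18z-0.377z^2$, which is at most $0.546$ for $z\ge0.67$.
\end{proof}

\subsection{The cone condition}
We now let $\lambda$ vary too, and measure its variation by $d=\frac{20}3\beta\dot\lambda$.

\begin{proposition}\label{cone}
There is $\rho=\rho(\alpha)<1$ with the following property. Let $H\in\K$ and $\lambda,\hat\lambda\in(0,\Lambda]$. If $(h,d)$ and $(\hat h,\hat d)$ satisfy the linearizations of \eqref{H} and \eqref{F}, then
\begin{equation}\label{co}
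\|\hat h\|\le\rho\max\{\|h\|,|d|\},\qquad |d|\le\rho\max\{\|h\|,|\hat d|\}.
\end{equation}
The same holds for the differences, in the coordinates $(b,S,\lambda)$, between two solutions of \eqref{H} and \eqref{F} with $H\in\K$ and $\lambda,\hat\lambda\in(0,\Lambda]$.
\end{proposition}

\begin{proof}
By Lemma \ref{forward}, the first inequality holds with the constant
\[
\max\Bigl\{0.661+0.15\cdot2.08,\ \frac{0.673+0.15\cdot3.82}{1.3},\ \tfrac32(0.476+0.15\cdot1.18)\Bigr\}<0.98 .
\]
By Lemma \ref{backward},
\[
|d|\le\frac{B|\hat d|+3.64\beta\|h\|}{B+3.75\beta}\le\frac{2.1+3.64\beta}{2.1+3.75\beta}\max\{\|h\|,|\hat d|\}.
\]
For differences, integrate along a segment in the convex set $\K\times(0,\Lambda]^2$. The inequalities of both lemmas are preserved by averaging.
\end{proof}

\section{Proof of the main results}

\begin{theorem}\label{rigid}
There is exactly one tower, and it is a constant sequence $(H^*,\lambda^*)$.
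\end{theorem}

\begin{proof}
The full family $q_t$ contains an infinitely renormalizable map \cite[Chapter II]{MS}, so a tower exists by Lemma \ref{limit}. Let $(h_n,d_n)$ be the difference between two towers, and put $M=\sup_n\max\{\|h_n\|,|d_n|\}$. By Propositions \ref{apriori} and \ref{cone}, $M$ is finite and $M\le\rho M$. So the two towers coincide. Since the shift of a tower is a tower, it is constant.
\end{proof}

The renormalization of a pair depends only on its inverse coordinates. So all the limit pairs in Lemma \ref{limit} are equal to a single analytic pair $f^*$, and $\R f^*=f^*$.

\begin{proof}[Proof of Theorem \ref{hyp}]
Let $T$ be the derivative of $\R$ at $f^*$, acting on smooth real variations of the pair. Then $A=D\widetilde\R(f^*)$ agrees with $T^N$ on real vectors. For such a variation $v$, let $(h_j,d_j)$ be the variation of the inverse coordinates induced by $T^jv$. By \eqref{co},
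\begin{equation}\label{exp}
|d_j|>\|h_j\|\quad\Longrightarrow\quad |d_{j+1}|\ge\rho^{-1}|d_j|>\|h_{j+1}\| .
\end{equation}

Keep $H=H^*$, move $\lambda$ through $\lambda^*$, and renormalize once. This gives a smooth curve of pairs through $f^*$ whose tangent satisfies $|d|>\|h\|$. The condition is open in the $C^3$ topology, so some polynomial variation satisfies it too. By \eqref{exp}, the spectral radius of $A$ is greater than $1$.

Let $U$ be the real part of the spectral subspace of $A$ for the eigenvalues of modulus at least $1$. It is nonzero, and it is finite dimensional because $A$ is compact. If $v\in U$ has $(h_0,d_0)=0$, then $\dot\lambda=0$ and, by analyticity, $\dot H\equiv0$. So $Tv=0$, which forces $v=0$. Thus $\max\{\|h_0\|,|d_0|\}$ is a norm on $U$.

Suppose $\dim U\ge2$. For each $j$ there is then a unit vector $v\in U$ with $d_{jN}=0$. By \eqref{exp}, $|d_i|\le\|h_i\|$ for all $i\le jN$. So \eqref{co} gives $\|A^jv\|\le\rho^{jN}$. This is impossible for large $j$, because $(A|_U)^{-1}$ has spectral radius at most $1$. Hence $\dim U=1$.
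\end{proof}

\begin{proof}[Proof of Theorem \ref{univ}]
By Lemma \ref{limit} and Theorem \ref{rigid}, every subsequence of $\R^nf$ has a further subsequence that converges uniformly to $f^*$. So $\R^nf\to f^*$. In particular $\R$ has no other periodic point.

If $f$ is analytic, Theorem \ref{cb} shows that a tail of its orbit is precompact in $\A_\delta\times\mathbb C$. The convergence therefore takes place in that space. By Theorem \ref{hyp} and the stable manifold theorem, $\R^nf$ lies on the local stable manifold of $f^*$ for all large $n$. This manifold is analytic of codimension one, and orbits on it converge exponentially.
\end{proof}

\appendix

\section{Elementary inequalities}

\begin{lemma}\label{A1}
Let $1<\alpha\le3$ and $0<r\le1/(\alpha+2.6)$. Then
\begin{gather*}
r(1+0.3\beta)\le0.28,\qquad r\Bigl(\frac1{1-\Lambda^2}+0.3\beta\Bigr)\le0.31,\qquad r\beta\le0.12,\\
\tfrac23\omega+0.554\,r(1+0.3\beta)\le0.36,\qquad \omega+\frac r{2\alpha}\le\frac5{12}.
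\end{gather*}
\end{lemma}

\begin{proof}
By convexity in $\alpha$, $\Lambda^2/(1-\Lambda^2)\le0.084+0.16(\alpha-1)$. After multiplication by $\alpha+2.6$, the first four inequalities follow from
\begin{gather*}
0.28\alpha+\frac{0.3}\alpha\ge0.572,\qquad 0.15\alpha+\frac{0.3}\alpha\ge0.418,\\
0.12\alpha+\frac1\alpha\ge0.688,\qquad \frac{2\alpha}{75}+\frac{0.1662}\alpha\ge0.118 .
\end{gather*}
Each of these holds by the inequality of arithmetic and geometric means. The fifth reduces to $(\alpha-1)(\alpha-6)\le0$.
\end{proof}

\begin{lemma}\label{A2}
Let $a\in\{2.4,\,2.6\}$ and $1\le\alpha\le3$. Then $\frac{\alpha+0.2}{\alpha+1.2}-\Lambda_a^2\le\frac12$. The function $\Phi_a$ of Step 3 is increasing, and
\[
\Phi_{2.4}(1)>0.072,\quad \Phi_{2.4}(2)>0.101,\quad \Phi_{2.6}(1)>0.025,\quad \Phi_{2.6}(2)>0.034 .
\]
\end{lemma}

\begin{proof}
It suffices to prove the first claim for $a=2.6$. It then reads $\alpha^3-2\alpha^2-2.6\alpha+5.408\ge0$, and the minimum of this cubic on $[1,3]$ exceeds $0.07$.

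With $p=\alpha+1$ and $s=a-1$,
\[
\Phi_a'(\alpha)=\frac{s-1}{p+s}+\frac2{2p+s-1}-\log\Bigl(1+\frac sp\Bigr).
\]
Since $\log(1+y)\le y(6+y)/(6+4y)$ for $y\ge0$, this is positive as soon as
\[
(3+3s-3s^2)p^2+\bigl(2s+\tfrac72s^2-\tfrac52s^3\bigr)p-\tfrac12s^3(s-1)>0 .
\]
That holds for $p\ge2$ and $s\in\{1.4,\,1.6\}$. The four values are obtained by substitution.
\end{proof}

\end{document}
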